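\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\abs}[1]{\lvert #1\rvert}
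\newcommand{\sym}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The orbit method over finite local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a finite commutative local ring of residue characteristic $p$. We
express the character degrees of $GL_n(R)$, with their multiplicities, in terms
of coadjoint orbits, as soon as $p$ exceeds a bound that depends on $n$ but not
on $R$. The same description applies to the unit group of every $R$-algebra that
is a subquotient of $M_n(R)$. In particular, Isaacs's fake degree conjecture,
which is false in general, holds for the nilpotent algebras of this kind, whatever
their nilpotence class. We prove an analogous theorem for the congruence kernels
of an arbitrary algebraic group and for the Sylow $p$-subgroups of a split
reductive group over $R$. These groups need not have an exponential map. Its place
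is taken by a linearization of the surface group relation in which the primes
occurring in denominators are bounded independently of the genus.
\end{abstract}

\section{Introduction}

In 1962, A.~Kirillov \cite{Ki} showed that the irreducible unitary
representations of a simply connected nilpotent Lie group correspond to its
coadjoint orbits. The same is true for a finite $p$-group of nilpotence class less
than $p$, and the character attached to an orbit $\Omega$ then has degree
$\abs{\Omega}^{1/2}$; see \cite{Ho,Ka,BS}. The bound on the class comes from the
denominators of the exponential series. It can be relaxed when long commutators
are divisible by $p$ \cite{GS}, but this does not help with a group as basic as
the kernel of $GL_n(\bF_q[t]/(t^r))\to GL_n(\bF_q)$ once $r>p$.

\medbreak

Something of the orbit method is known to survive beyond this range.
I.M.~Isaacs \cite{Is} proved that if $J$ is a finite nilpotent $\bF_q$-algebra,
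then the character degrees of the algebra group $1+J$ are powers of $q$.
M.~Boyarchenko \cite{Bo} extended this to all easy unipotent groups, by geometric
methods designed to replace the orbit method in small characteristic. These
theorems do not say which powers occur, or how often. Isaacs's \emph{fake degree
conjecture} predicted that for $1+J$ the answer is still given by the square roots
of the sizes of the coadjoint orbits. It was disproved by A.~Jaikin-Zapirain
\cite{Ja} for $p=2$, and in \cite{GJJ} for every $p$.

\medbreak

The same obstacle appears in the representation theory of groups over finite local
rings. For $GL_3$ over a principal ideal ring of length $r$ and characteristic
$p$, the character degrees were found by the orbit method in \cite{AKOV} under the
assumption $p\geq 3r$. A detailed analysis by U.~Onn, A.~Prasad and P.~Singla
\cite{OPS} later reduced the assumption to $p>3$. For a general group scheme,
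I.~Hadas \cite{Ha} compared the degrees over $\bF_q[t]/(t^r)$ with those over
truncated Witt vectors, with a bound on $p$ that depends on $r$. The absence of an
orbit method in characteristic $p$ is discussed in \cite{SZ,OPS}. All these works
concern discrete valuation rings and their quotients.

\medbreak

We show that, as far as character degrees are concerned, the bound on the
nilpotence class can be replaced by a bound on the size of the matrices. For each
$n$ there is a finite set of primes outside of which the fake degree conjecture
holds for all nilpotent subquotients of $M_n(R)$, over \emph{all} finite
commutative local rings $R$. The bijection between orbits and characters can be
chosen equivariantly (Theorem \ref{t:main1}). We then determine the degrees of all
irreducible characters of the full unit group, for instance of $GL_n(R)$ (Theorem
\ref{t:main2}). The answer has the same shape as M.~Duflo's orbit method for real
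algebraic groups \cite{Du}. Theorem \ref{t:groups} treats unipotent groups coming
from an arbitrary algebraic group.

\medbreak

The starting point is Frobenius's formula, which expresses the character degrees of
a finite group through the number of solutions of the relation defining a surface
group. It was applied to groups over local rings in \cite{AA,Ha}. In
characteristic $0$ this relation is formally equivalent to its quadratic part, by
the theorem of W.~Goldman and J.~Millson \cite{GM}. For a fixed genus, Artin
approximation spreads the equivalence out to almost all primes. This is not enough
for us, because the number of genera needed to recover the degrees grows with $R$.
Our main technical result, Theorem \ref{t:linear}, shows that one finite set of
excluded primes works in every genus.

\medbreak

Our bound on $p$ is not explicit, and our bijections are not canonical. They give
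degrees and stabilizers, but not character values (see Remark \ref{r:limits}).

\section{Main definitions and results}\label{s:results}

\subsection{Conventions}

Throughout, $R$ is a finite commutative local ring with maximal ideal $\fm$ and
residue field $k$ of characteristic $p$. Algebras over $R$ are finite and
associative. Unless they are called nilpotent, they are unital, and subalgebras
contain the unit. Ideals are two-sided, and $J(A)$ is the Jacobson radical of $A$.
We write $\Irr(\Gamma)$ for the set of irreducible complex characters of a finite
group $\Gamma$, and $M^\vee=\Hom(M,\bC^\times)$ for a finite abelian group $M$.
Square brackets denote the Lie bracket.

\begin{defin}
An $R$-algebra has \emph{size at most $n$} if it is a quotient of a subalgebra of
$M_n(R)$.
\end{defin}

This property passes to subalgebras. If an $R$-module $M$ has $n$ generators, then
$\End_R(M)$ has size at most $n$, being a quotient of the algebra of matrices that
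preserve the kernel of $R^n\to M$. Hence any algebra that has $n$ generators as an
$R$-module has size at most $n$.

\subsection{The orbit method for algebra groups}\label{ss:orbits}

Let $J$ be a nilpotent ideal of an $R$-algebra $A$. The group $A^\times$ acts on
$J^\vee$ by conjugation, and the orbits of its normal subgroup $1+J$ are the
\emph{coadjoint orbits}. For $f\in J^\vee$ put
\[
A_f=\{a\in A \mid f([a,y])=1 \text{ for all } y\in J\}.
\]
The identities $[ab,y]=[a,by]+[b,ya]$ and $aya^{-1}-y=[a,ya^{-1}]$ show that $A_f$
is a subalgebra and that $A_f^\times$ is the stabilizer of $f$. If $\Omega$ is the
coadjoint orbit of $f$, then $\abs{\Omega}=[J:J\cap A_f]$. The subalgebra
\[
A_\Omega=A_f+J
\]
depends only on $\Omega$, and $A_\Omega^\times$ is the stabilizer of $\Omega$ in
$A^\times$.

\begin{thm}[Main Theorem 1]\label{t:main1}
For every $n$ there is a positive integer $N(n)$ with the following property.
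Suppose that $p\nmid N(n)$, that $A$ is an $R$-algebra of size at most $n$, and
that $J\supset\fm A$ is a nilpotent ideal of $A$. Then there is an
$A^\times$-equivariant bijection $\Omega\mapsto\chi_\Omega$ from the set of
coadjoint orbits in $J^\vee$ onto $\Irr(1+J)$ such that
$\chi_\Omega(1)=\abs{\Omega}^{1/2}$.
\end{thm}

\begin{cor}\label{c:fake}
Let $J$ be a nilpotent $R$-algebra that embeds in $M_{n-1}(R)$, or that has $n-1$
generators as an $R$-module. If $p\nmid N(n)$, then for every $d$ the number of
irreducible characters of $1+J$ of degree $d$ equals the number of coadjoint
orbits of size $d^2$.
\end{cor}

Indeed, $A=R\oplus J$ has size at most $n$. Apply the theorem to the ideal
$\fm\oplus J$. The corresponding group is $(1+\fm)\times(1+J)$, and the central
factor multiplies both numbers by $\abs{\fm}$.

\subsection{Admissible pairs}\label{ss:admissible}

To pass from $1+J(A)$ to $A^\times$ we use an additive counterpart of the
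reduction process of \cite{Bo}, from which we also borrow the term ``admissible
pair.'' Given $f\in A^\vee$, put $B_0=A$ and define
\begin{equation}\label{e:process}
J_i=J(B_i),\qquad
B_{i+1}=\{b\in B_i\mid f([b,y])=1\text{ for all }y\in J_i\}+J_i.
\end{equation}
The subalgebras $B_i$ decrease. Their radicals increase, since $J_i$ is a
nilpotent ideal of $B_{i+1}$.

\begin{defin}
Let $B$ be the stable value of the sequence $B_i$, and let $\Omega\subset
J(B)^\vee$ be the coadjoint orbit of the restriction of $f$. A pair $(B,\Omega)$
obtained in this way from some $f\in A^\vee$ is called \emph{admissible} for $A$.
We write $\overline B=B/J(B)$.
\end{defin}

\subsection{Characters of unit groups}

\begin{thm}[Main Theorem 2]\label{t:main2}
Let $A$ be an $R$-algebra of size at most $n$, and suppose that $p\nmid N(n)$.
Choose a set $\mathcal P$ of representatives of the $A^\times$-conjugacy classes
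of admissible pairs for $A$. There is a bijection
\[
\coprod_{(B,\Omega)\in\mathcal P}\Irr\bigl(\overline B^{\times}\bigr)
\longrightarrow \Irr(A^\times)
\]
under which $(B,\Omega,\tau)$ goes to a character that is induced from $B^\times$
and has degree
\[
[A^\times:B^\times]\cdot\abs{\Omega}^{1/2}\cdot\tau(1).
\]
\end{thm}

The group $\overline B^\times$ is a product of general linear groups over finite
fields, so the numbers $\tau(1)$ are known by the work of J.A.~Green \cite{Gr}.
Everything else in the theorem is linear algebra over $R$. The theorem applies to
$GL_n(R)$, to its subgroups of block triangular matrices, and to the automorphism
group of every $R$-module with $n$ generators. Here $R$ can be any finite local
quotient of $\bF_q[[t_1,\dots,t_m]]$ or $\bZ_p[[t_1,\dots,t_m]]$, with $m$
arbitrary.

\subsection{From algebra groups to algebraic groups}\label{ss:groups}

Let $G$ be an affine group scheme of finite type over $\bZ$, and let
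$\lambda:\bG_m\to G$ be a homomorphism. After inverting an integer, $G$ is smooth
and its Lie algebra is a sum of free modules $\fg_w$, on which $\Ad\lambda(t)$
acts by $t^w$. Let $U_\lambda\subset G$ be the subgroup of elements $h$ with
$\lim_{t\to0}\lambda(t)h\lambda(t)^{-1}=1$. Let $\Gamma\subset G(R)$ be the
preimage of $U_\lambda(k)$, and put
\[
\fk=\bigoplus_{w>0}(\fg_w\otimes R)\ \oplus\ \bigoplus_{w\leq0}(\fg_w\otimes\fm).
\]
If $\lambda$ is trivial, $\Gamma$ is the kernel of $G(R)\to G(k)$. If $G$ is split
reductive and $\lambda$ is regular, $\Gamma$ is a Sylow $p$-subgroup of $G(R)$.

\begin{thm}\label{t:groups}
There is a positive integer $N(G,\lambda)$ such that for every $R$ with $p\nmid
N(G,\lambda)$ and every $d$, the number of irreducible characters of $\Gamma$ of
degree $d$ equals the number of $\Gamma$-orbits in $\fk^\vee$ of size $d^2$.
\end{thm}

\begin{rem}\label{r:limits}
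Some primes must be excluded in Theorem \ref{t:main1}: the counterexamples of
\cite{GJJ} show that every prime divides $N(n)$ for some $n$. Also, Kirillov's
character formula cannot be added to the statement, even for $n=1$. If
$R=\bF_p[t]/(t^{p+1})$, then $1+\fm$ has characters of order $p^2$, while all
characters of $\fm$ have order dividing $p$.
\end{rem}

\subsection{Example: the group $GL_2(R)$}

Let $A=M_2(R)$, $q=\abs{k}$ and $E=\fm^\vee$. The trace pairing identifies
$f\in J(A)^\vee$ with a matrix $\xi\in M_2(E)$, and $A_f$ is the commutant of
$\xi$. If $A_f$ contains an element $a$ that is not scalar modulo $\fm$, then
$\xi\in E+Ea$, and $B_1$ is either $A$ or $R[a]+J(A)$. Over a principal ideal ring
this is the only case. Over other rings there can be matrices $\xi$ that commute
with no such $a$, and for these the process stops at $B=R+J(A)$. When $p\nmid
N(2)$, each conjugacy class of the resulting orbits $\Omega$ accounts for $q-1$
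characters of degree $q(q^2-1)\abs{\Omega}^{1/2}$.

\section{The structure of the proofs}

\subsection{Step 1}

We compare a product $\Phi_g$ of $g$ commutators with the sum
$\mu_g=\sum[x_i,y_i]$. The latter depends only on the tensor
$S=\sum x_i\otimes y_i$, which lies in a space that is independent of $g$. We look
for a function $\Psi(S)$ that equals $\Phi_g$ after a change of variables, and
for a single identity that adds one more commutator. Over $\bQ$ one can take
$\Psi=\exp\mu_g$, but this series has every prime in its denominators.

\subsection{Step 2}

We replace the exponential by an \emph{algebraic} power series. Artin
approximation cannot be applied to the identity of Step 1, because the unknown
$\Psi$ occurs there with two different arguments. Instead we construct $\Psi$
first, by nested approximation in the single genus $\dim\fg$, followed by an
averaging argument. With $\Psi$ fixed, the identity becomes an ordinary system of
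equations. Algebraic series involve only finitely many primes in their
denominators, and this gives Theorem \ref{t:linear}.

\subsection{Step 3}

For matrix algebras we use the symbol $(1+xy)(1+yx)^{-1}$ in place of the group
commutator. It depends only on $x\otimes y$, so the change of variables converges
when $y$ lies in a nilpotent ideal and $x$ is arbitrary. This yields equalities
between numbers of solutions in finite algebras (Section \ref{s:counting}).

\subsection{Step 4}

Fourier analysis turns these equalities into statements about the degrees and
stabilizers of characters, and Clifford theory completes the argument (Section
\ref{s:proofs}). The facts about power series that we need are collected in the
Appendix.

\section{Linearization of the surface relation}\label{s:linear}

\subsection{Setup}\label{ss:setup}

A \emph{formal map} between finite dimensional $\bQ$-vector spaces is a tuple of
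power series without constant term. It is \emph{algebraic} if its components are
algebraic over the polynomial ring. Compositions of algebraic formal maps are
algebraic. An \emph{operator series} is a power series with values in $\End(\fg)$
and constant term $1$.

We treat two cases at once. In each of them we have a Lie algebra $\fg$ over
$\bQ$, an algebraic formal group law $*$ on $\fg$, an algebraic formal map
$c:\fg^2\to\fg$, and a reductive group $L$ that acts linearly on $\fg$ and
preserves $*$ and $c$.

\smallbreak
\noindent\textbf{Case A.} Here $\fg=M_n(\bQ)$ and $L=GL_n$, with $x*y=x+y+xy$ and
\[
1+c(x,y)=\sym{x}{y}:=(1+xy)(1+yx)^{-1}.
\]
This expression is familiar from algebraic $K$-theory and from multiplicative
preprojective algebras \cite{CS}.

\smallbreak
\noindent\textbf{Case G.} Here $G$ and $\lambda$ are as in \S\ref{ss:groups},
$\fg$ is the Lie algebra of $G_\bQ$, and $L=\bG_m$ acts through $\lambda$. Choose
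$L$-homogeneous regular functions $z_j$ that vanish at $1$ and whose differentials
form a basis of $\fg^*$. They identify the formal completions of $G_\bQ$ and
$\fg$, and the expansion of any regular function in the $z_j$ is algebraic. We let
$*$ and $c$ be the expansions of the product and of the group commutator.

\smallbreak
Let $\exp:\fg\to\fg$ be the exponential of the formal group $(\fg,*)$; in Case A
it is $e^z-1$. Put $T=\fg\otimes\fg$, let $\beta:T\to\fg$ be the bracket, and
define on $\fg^{2g}$
\[
\Phi_g=c(x_1,y_1)*\dots*c(x_g,y_g),\qquad
\sigma_g=\sum_i x_i\otimes y_i,\qquad \mu_g=\beta\circ\sigma_g .
\]
In Case G, \emph{equivariant} means $L$-equivariant. In Case A we require in
addition equivariance for the \emph{scalings} $(x_i,y_i)\mapsto(t_ix_i,t_i^{-1}y_i)$.
These act trivially on $T$, on $\End(\fg)$ and on the target of $\Phi_g$.

\begin{thm}\label{t:linear}
In either case there is a positive integer $N$ with the following property. For
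every $g$ there are an equivariant formal automorphism $\Theta_g$ of $\fg^{2g}$,
tangent to the identity, and an equivariant operator series $u_g$ on $\fg^{2g}$,
both with coefficients in $\bZ[1/N]$, such that
\[
\Phi_g\circ\Theta_g=u_g\cdot\mu_g .
\]
In Case A, the operator $u_g$ is left multiplication by a matrix.
\end{thm}

\subsection{Adding one commutator}

\begin{defin}
An equivariant formal map $\Psi:T\to\fg$ \emph{admits fusion} if there are
equivariant operator series $\alpha,\alpha'$ and an equivariant formal map $(a,b)$
to $\fg^2$, all in the variables $(x,y,S)\in\fg^2\times T$, such that
\begin{equation}\label{e:fusion}
\Psi(S+x\otimes y)=\Psi\bigl((\alpha\otimes\alpha')S\bigr)*c(a,b)
\end{equation}
and the restriction of $(a,b)$ to $S=0$ is tangent to the identity.
\end{defin}

\begin{lem}\label{l:iterate}
If $\Psi$ admits fusion, then for every $g$ there is an equivariant formal
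automorphism $\theta_g$ of $\fg^{2g}$, tangent to the identity, with
$\Phi_g\circ\theta_g=\Psi\circ\sigma_g$. Its coefficients lie in any subring of
$\bQ$ that contains those of $\alpha,\alpha',a,b$.
\end{lem}

\begin{proof}
For $g=0$ there is nothing to prove. For $g\geq1$, evaluate $\alpha,\alpha',a,b$
at $(x_g,y_g,\sigma_{g-1})$ and put
\[
\theta_g=\bigl(\theta_{g-1}(\alpha x_1,\alpha'y_1,\dots,\alpha x_{g-1},\alpha'y_{g-1}),\,a,\,b\bigr).
\]
The required identity follows from \eqref{e:fusion}. The map $\theta_g$ is tangent
to the identity because $\sigma_{g-1}$ is quadratic.
\end{proof}

The next proof is the usual construction of a symplectic expansion \cite{Ma}, with
one more variable.

\begin{lem}\label{l:exp}
The map $\Psi_0=\exp\circ\beta$ admits fusion.
\end{lem}

\begin{proof}
Consider the completed free associative $\bQ$-algebra on $x,y,z$, of degrees
$1,1,2$. In Case A, let $\cF$ be its augmentation ideal and $C(a,b)=\sym{a}{b}$.
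In Case G, let $\cF$ be the closed Lie subalgebra generated by $x,y,z$ and
$C(a,b)=e^ae^be^{-a}e^{-b}$. We look for $a,b,v\in\cF$, with $a\equiv x$ and
$b\equiv y$ modulo terms of degree at least $2$, such that
\[
W:=\log\bigl(e^ve^ze^{-v}\,C(a,b)\bigr)-z-[x,y]=0.
\]
For any such $a,b,v$, all terms of $W$ have degree at least $3$ and lie in
$[\cF,\cF]$. In Case G this follows from the Campbell--Hausdorff formula. In Case
A, use that $\log$ is additive modulo commutators and that
$\log(1+ab)\equiv\log(1+ba)$. In both cases $[\cF,\cF]$ is spanned in each degree
by brackets with the generators. So if the lowest term of $W$ has degree $m$, it
can be written as
\[
[\xi,y]+[x,\eta]+[\omega,z]
\]
with $\xi,\eta,\omega\in\cF$ homogeneous of degrees $m-1,m-1,m-2$. Replacing
$(a,b,v)$ by $(a-\xi,b-\eta,v-\omega)$ removes this term and creates only terms of
higher degree. Starting from $(x,y,0)$, we obtain a solution in the limit. In Case
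A, give $x,y,z$ the weights $1,-1,0$; then $a,b,v$ can be kept homogeneous of
weights $1,-1,0$ throughout.

Now substitute $z=\beta(S)$, take $\alpha=\alpha'=e^{\ad v}$, and in Case G
replace $a,b$ by $\exp a,\exp b$. Since
$\beta((\alpha\otimes\alpha)S)=\alpha\beta(S)$, we get \eqref{e:fusion}.
\end{proof}

Call a formal automorphism $\tau$ of $T$ \emph{elementary} if
$\tau(S)=(\gamma(S)\otimes\gamma'(S))S$ for some equivariant operator series
$\gamma,\gamma'$ on $T$. Its inverse is also elementary, with the operator series
$(\gamma\circ\tau^{-1})^{-1}$ and $(\gamma'\circ\tau^{-1})^{-1}$.

\begin{lem}\label{l:elementary}
If $\tau$ is elementary, then $\Psi_0\circ\tau$ admits fusion.
\end{lem}

\begin{proof}
Evaluating $\gamma,\gamma'$ at $S+x\otimes y$, we have
$\tau(S+x\otimes y)=(\gamma\otimes\gamma')S+\gamma x\otimes\gamma'y$. Apply Lemma
\ref{l:exp} at the point $(\gamma x,\gamma'y,(\gamma\otimes\gamma')S)$. This gives
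\[
(\Psi_0\circ\tau)(S+x\otimes y)=\Psi_0(S')*c(a,b),\qquad
S'=(\alpha\gamma\otimes\alpha'\gamma')S .
\]
Finally, $\Psi_0(S')=(\Psi_0\circ\tau)(\tau^{-1}(S'))$, and $\tau^{-1}$ is
elementary.
\end{proof}

\subsection{An algebraic substitute for the exponential}

\begin{prop}\label{p:algebraic}
There is an elementary $\tau$ such that $\Psi_0\circ\tau$ is algebraic.
\end{prop}

\begin{proof}
Let $d=\dim\fg$ and $\sigma=\sigma_d$. By Lemmas \ref{l:iterate} and \ref{l:exp},
the equation
\[
\Phi_d\circ\theta=\Psi\circ\sigma
\]
has a formal $L$-equivariant solution $(\theta_0,\Psi_0)$, with $\theta_0$ tangent
to the identity. By Lemma \ref{l:approx}, it has an algebraic $L$-equivariant
solution $(\theta,\Psi)$, with $\theta$ tangent to the identity. Hence
\begin{equation}\label{e:kappa}
\Psi\circ\sigma=\Psi_0\circ\sigma\circ\kappa,
\end{equation}
where $\kappa=\theta_0^{-1}\circ\theta$.

View a point of $\fg^{2d}$ as a pair $(X,Y)$ of $d\times d$ matrices with columns
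$x_i$ and $y_i$, so that $\sigma=XY^t$. The group $GL_d$ acts by
$h\cdot(X,Y)=(Xh^{-1},Yh^t)$ and preserves $\sigma$. By Lemma \ref{l:average}, we
may change $\kappa$ in \eqref{e:kappa} so that it commutes with $L\times GL_d$ and
is still tangent to the identity.

Write $\kappa=(\kappa_1,\kappa_2)$, and let $P$ be a homogeneous component of
$\kappa_1$. Then $P(Xh^{-1},Yh^t)=P(X,Y)h^{-1}$. Taking $h$ scalar shows that $P$
has bidegree $(j+1,j)$ for some $j$. Taking $h=X$ gives $P(X,Y)=P(1,\sigma^t)X$,
first for invertible $X$ and hence for all $X$. Summing over the components, we
get $\kappa_1=\gamma(\sigma)X$ for an operator series $\gamma$. In the same way
$\kappa_2=\gamma'(\sigma)Y$. The map $\sigma$ is surjective, so $\gamma$ and
$\gamma'$ are unique, and therefore $L$-equivariant. They define an elementary
$\tau$ with $\sigma\circ\kappa=\tau\circ\sigma$. Using the surjectivity of
$\sigma$ again, we deduce from \eqref{e:kappa} that $\Psi=\Psi_0\circ\tau$.
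\end{proof}

\subsection{Proof of Theorem \ref{t:linear}}

Fix $\Psi=\Psi_0\circ\tau$ as in Proposition \ref{p:algebraic}. Then
\eqref{e:fusion} is a system of algebraic equations for the unknowns
$\alpha-1,\alpha'-1,a,b$. It has a formal equivariant solution by Lemma
\ref{l:elementary}. By Lemma \ref{l:approx}, it has an algebraic equivariant
solution with the same linear terms.

Next, consider the equation
\begin{equation}\label{e:straighten}
\Psi\bigl((\delta\otimes\delta')S\bigr)=u\cdot\beta(S)
\end{equation}
for equivariant operator series $\delta,\delta',u$ on $T$, where in Case A we
require $u$ to be left multiplication by a matrix. It has a formal solution. To
see this, take $\delta,\delta'$ defining $\tau^{-1}$, and write $\exp(z)=u(z)z$.
In Case A we can take $u(z)=(e^z-1)/z$, and in Case G an equivariant $u$ is given
by Euler's formula for the homogeneous components of $\exp$. By Lemma
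\ref{l:approx}, there is an algebraic equivariant solution of
\eqref{e:straighten}.

By Lemma \ref{l:eisenstein}, there is an $N$ such that the finitely many algebraic
series $*,c,\alpha,\alpha',a,b,\delta,\delta',u$ have coefficients in $\bZ[1/N]$.
With $\theta_g$ as in Lemma \ref{l:iterate}, put
\[
\Theta_g=\theta_g\bigl(\delta(\sigma_g)x_1,\delta'(\sigma_g)y_1,\dots,
\delta(\sigma_g)x_g,\delta'(\sigma_g)y_g\bigr),\qquad u_g=u(\sigma_g).
\]
Then $\Phi_g\circ\Theta_g=\Psi((\delta\otimes\delta')\sigma_g)=u_g\cdot\mu_g$. \qed

\section{Counting solutions in finite algebras}\label{s:counting}

\subsection{Statement of the result}

We define $N(n)$ to be the product of $6\cdot n!$ and the integers given by Case A
of Theorem \ref{t:linear} for the matrix sizes $1,\dots,n$. In this section $A$ is
an $R$-algebra of size at most $n$, and $p\nmid N(n)$.

\begin{defin}
A \emph{tower} in $A$ is a sequence of pairs $(B_i,J_i)$, $1\leq i\leq g$, where
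$B_1\supset\dots\supset B_g$ are subalgebras of $A$, each $J_i$ is a nilpotent
ideal of $B_i$, and $\fm A\subset J_1\subset\dots\subset J_g$. Repetitions are
allowed.
\end{defin}

\begin{prop}\label{p:count}
Let $(B_i,J_i)$ be a tower, and let $X_i\subset B_i$ be subsets such that either
\begin{enumerate}
\item[(a)] each $X_i$ is equal to $B_i$ or to $J_i$, or
\item[(b)] all the $J_i$ are equal to one ideal $J$, and each $X_i$ is a coset of $J$.
\end{enumerate}
Then the equations
\[
\sym{x_1}{y_1}\cdots\sym{x_g}{y_g}=1\qquad\text{and}\qquad
[x_1,y_1]+\dots+[x_g,y_g]=0
\]
have the same number of solutions with $x_i\in X_i$ and $y_i\in J_i$.
\end{prop}

\subsection{Evaluation of equivariant series}

Suppose for now that $A\subset M_n(R)$. Fix a tower and put
$W=\prod_i(B_i\times J_i)$. Call a power series on $M_n^{2g}$, with values in
$M_n$ and coefficients in $\bZ[1/N(n)]$, \emph{balanced} if it is
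$GL_n$-equivariant and transforms under the scalings like one of $1,x_i,y_i$. We
refer to this as its \emph{type}. The series $\Phi_g$, $\mu_g$, $u_g$ and the
components of $\Theta_g^{\pm1}$ are balanced.

S.~Donkin \cite{Do} proved that the ring of $GL_n$-invariant integral polynomials
in several matrices is generated by the coefficients of the characteristic
polynomials of products of these matrices. Since $n!$ is inverted, traces of
products suffice. Apply this to $\tr(Fz)$, where $F$ is a homogeneous component of
a balanced series and $z$ is one more matrix. We find that $F$ is a
$\bZ[1/N(n)]$-linear combination of \emph{trace monomials}
\[
\tr(w_1)\cdots\tr(w_s)\,w_0,
\]
where the $w_l$ are words in the letters $x_j,y_j$, and only $w_0$ may be empty.
In each of these monomials $x_j$ and $y_j$ occur equally often for every $j$,
apart from one surplus letter if the type is $x_i$ or $y_i$. We consider only
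monomials of these types.

\begin{lem}\label{l:evaluate}
\begin{enumerate}
\item[(a)] There is a $D$ such that all trace monomials of degree greater than $D$
vanish on $W$.
\item[(b)] A nonconstant trace monomial of type $1$ maps $W$ into $J_g$. One of
type $y_i$ maps $W$ into $J_i$, and one of type $x_i$ maps $W$ into $B_i$.
\item[(c)] The value of a trace monomial of type $x_i$ lies in $J_i$ at the points
of $W$ where $x_i\in J_i$. If its degree exce eds $1$ and all the $J_l$ are equal,
its value always lies in $J_i$.
\end{enumerate}
\end{lem}

\begin{proof}
A product of elements of $B_j$ with one factor in $J_j$ lies in $J_j$. It is
therefore nilpotent, and its trace lies in $\fm$.

(a) Choose $e$ with $\fm^e=0$ and $J_g^e=0$. Consider a monomial that does not
vanish on $W$, and suppose that it has at most $m$ letters of index less than $j$.
Delete these letters from $w_0$ and from the traces that contain them. This leaves
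at most $m+1$ segments, each of which is a product of elements of $B_j$ and so
contains $y_j$ fewer than $e$ times. Among the other traces, fewer than $e$ contain
$y_j$, and each contains it fewer than $e$ times. Thus $y_j$ occurs fewer than
$e(m+1+e)$ times, and $x_j$ occurs at most once more than $y_j$. Induction on $j$
bounds the degree.

(b), (c) Let $j$ be the least index that occurs in the monomial, so that all its
letters take values in $B_j$. Suppose that one of these values lies in $J_j$. If
the letter in question is in $w_0$, the value of the monomial lies in $J_j$. If it
is in a trace, the value lies in $\fm A\subset J_j$. This applies whenever $y_j$
occurs, and $j\leq i$ for the types $x_i$ and $y_i$. If $y_j$ does not occur, then
the type is $x_i$ and $j=i$, so the value lies in $B_i$. In this case the same
argument applies under either hypothesis of (c).
\end{proof}

By part (a), balanced series can be evaluated on $W$, and by part (b), the maps
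$\Theta_g^{\pm1}$ take $W$ into itself. Evaluation is compatible with composition.
Indeed, if $F$ is balanced, then $F\circ\Theta_g^{\pm1}$ agrees up to degree $D$
with the composition of the truncations at degree $D$. The latter is a balanced
polynomial, so its terms of higher degree vanish on $W$. For the same reason,
evaluation is compatible with the products that occur in $\Phi_g$ and in
$u_g\mu_g$. In particular, $\Theta_g$ permutes $W$, and the value of $1+\Phi_g$ is
$\prod\sym{x_i}{y_i}$.

\subsection{Proof of Proposition \ref{p:count}}

Write $A=A'/I$ with $A'\subset M_n(R)$. The image of $I$ in $A'/J(A')$ is a direct
factor, and its unit lifts to an idempotent $1-\epsilon\in I$. Replace $A'$ by
$\epsilon A'\epsilon$, which is a subalgebra of
$\epsilon M_n(R)\epsilon\cong M_{n'}(R)$ for some $n'\leq n$ and still maps onto
$A$. We may thus assume that $I$ is nilpotent. Replace $B_i,J_i,X_i$ by their
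preimages in $A'$. This gives a tower in $A'$, and we must show that $\Phi_g$ and
$\mu_g$ take values in $I$ at the same number of points of
$W'=\prod(X_i\times J_i)$.

By Lemma \ref{l:evaluate}(b) and (c), the permutation $\Theta_g$ of $W$ maps $W'$
into itself, so it permutes $W'$. For $w\in W'$ we have
$\Phi_g(\Theta_g(w))=u_g(w)\mu_g(w)$, where $u_g(w)\in1+J_g$ is a unit of $A'$.
Hence $\Phi_g(\Theta_g(w))\in I$ if and only if $\mu_g(w)\in I$. \qed

\section{The proofs of the main results}\label{s:proofs}

In \S\S\ref{ss:fourier}--\ref{ss:proof2} we keep the assumptions of Section
\ref{s:counting}.

\subsection{Fourier transforms of commutators}\label{ss:fourier}

Let $J$ be a nilpotent ideal of $A$. For $a\in A$, define a central element of the
group algebra of $1+J$ by
\[
z_a=\abs{J}^{-2}\sum_{x\in a+J,\ y\in J}\sym{x}{y}.
\]
For $\chi\in\Irr(1+J)$, let $A_\chi$ be the set of $a\in A$ such that $z_a$ acts
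by a nonzero scalar in the representation with character $\chi$.

\begin{lem}\label{l:fourier}
\begin{enumerate}
\item[(a)] If $a\in A_\chi$, this scalar is $\chi(1)^{-2}$. The set $A_\chi$
contains $J$, and $A_\chi\cap A^\times$ is the stabilizer of $\chi$.
\item[(b)] If $f\in J^\vee$ has coadjoint orbit $\Omega$, then the average of
$f([x,y])$ over $x\in a+J$ and $y\in J$ is $\abs{\Omega}^{-1}$ when
$a\in A_\Omega$, and $0$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose first that $a$ is a unit. Then $\sym{x}{y}=xhx^{-1}h^{-1}$, where
$h=1+yx$ runs over $1+J$ and $x$ runs over $(1+J)a$. Averaging over $x$ and using
Schur's lemma, we see that the scalar is
\[
\chi(1)^{-2}\cdot\abs{J}^{-1}\sum_{h\in1+J}\chi(aha^{-1})\chi(h^{-1}).
\]
This is $\chi(1)^{-2}$ if $a$ fixes $\chi$, and $0$ otherwise.

Now let $m\in\bZ$ and $x'=x(1+my)+m$. Then $1+x'y=(1+xy)(1+my)$ and
$1+yx'=(1+yx)(1+my)$, so $\sym{x'}{y}=\sym{x}{y}$. For fixed $y$, the map
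$x\mapsto x'$ is a bijection from $a+J$ onto $a+m+J$. Thus $z_{a+m}=z_a$. A lift
of $a$ to $M_n(R)$ has at most $n$ eigenvalues modulo $\fm$, and $p>n$, so $a+m$
is a unit for some $m$. This reduces the first assertion to the case of units. It
also gives $z_a=z_1$ for $a\in J$, whence $J\subset A_\chi$.

(b) The average over $y$ is $1$ if $x\in A_f$ and $0$ otherwise. The set
$(a+J)\cap A_f$ is a coset of $J\cap A_f$ if $a\in A_\Omega$, and is empty
otherwise.
\end{proof}

We will use two standard formulas. Let $P$ be a finite group, and let
$h_1,\dots,h_g$ be independent random elements of $P$ whose distributions are
central elements $z_1,\dots,z_g$ of $\bC[P]$. If $z_i$ acts by the scalar
$\omega_\psi(z_i)$ in the representation with character $\psi$, then
\begin{equation}\label{e:group-fourier}
\abs{P}\cdot\Pr[h_1\cdots h_g=1]=\sum_{\psi\in\Irr(P)}\psi(1)^2\prod_i\omega_\psi(z_i).
\end{equation}
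For independent random elements $v_i$ of a finite abelian group $M$, this reads
\begin{equation}\label{e:add-fourier}
\abs{M}\cdot\Pr[v_1+\dots+v_g=0]=\sum_{f\in M^\vee}\prod_i\mathbb E\,f(v_i).
\end{equation}

\subsection{Proof of Theorem \ref{t:main1}}

Let $X\subset A$ be any subset, and let $g>\abs{X}$. Apply Proposition
\ref{p:count}(b) with $B_i=A$, to the cosets $a+J$ for $a\in X$ together with
$g-\abs{X}$ copies of $J$. By Lemma \ref{l:fourier}, \eqref{e:group-fourier} and
\eqref{e:add-fourier}, we get
\[
\sum_{\chi:\ X\subset A_\chi}\chi(1)^{2-2g}
=\sum_{\Omega:\ X\subset A_\Omega}\abs{\Omega}^{1-g}.
\]
This holds for all large $g$, so the terms with $\chi(1)=d$ and those with
$\abs{\Omega}=d^2$ are equal in number. Inclusion--exclusion in $X$ then gives
\[
\#\{\chi\mid\chi(1)=d,\ A_\chi=X\}=\#\{\Omega\mid\abs{\Omega}=d^2,\ A_\Omega=X\}.
\]
In particular, \emph{every $A_\chi$ is a subalgebra of $A$}, and $A_\chi^\times$
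is the stabilizer of $\chi$. Moreover, every subgroup of $A^\times$ is the
stabilizer of as many characters of degree $d$ as orbits of size $d^2$. Two finite
$A^\times$-sets with this property are isomorphic. \qed

\subsection{Several ideals at once}

Let $(C_i,J_i)$, $0\leq i\leq r$, be a tower in $A$. The group $1+J_r$ is contained
in each $C_i^\times$, so it normalizes each $1+J_i$. For $\psi\in\Irr(1+J_r)$, let
$\chi_i$ be an irreducible constituent of its restriction to $1+J_i$. For a
coadjoint orbit $\Omega\subset J_r^\vee$, choose $f\in\Omega$, and let $\Omega_i$
be the coadjoint orbit in $J_i^\vee$ of the restriction of $f$. Call $\psi$
\emph{stable} if $(C_i)_{\chi_i}=C_i$ for all $i$, and call $\Omega$ \emph{stable}
if $(C_i)_{\Omega_i}=C_i$ for all $i$. The objects $\chi_i$ and $\Omega_i$ are
unique up to the action of $1+J_r$. Hence stability is well defined, and in the
stable case they are unique.

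\begin{prop}\label{p:stable}
For every $d$, the number of stable characters of degree $d$ equals the number of
stable orbits of size $d^2$.
\end{prop}

\begin{proof}
The averages of $\sym{x}{y}$ over $J_i\times J_i$ and over $C_i\times J_i$ are
central in $\bC[1+J_r]$. By Lemma \ref{l:fourier}(a), they act in the
representation with character $\psi$ by the scalars
\[
s_i(\psi)=\chi_i(1)^{-2},\qquad
s'_i(\psi)=s_i(\psi)\cdot\abs{(C_i)_{\chi_i}}/\abs{C_i}.
\]
By Lemma \ref{l:fourier}(b), the averages of $f([x,y])$ over the same sets are
\[
s_i(\Omega)=\abs{\Omega_i}^{-1},\qquad
s'_i(\Omega)=s_i(\Omega)\cdot\abs{(C_i)_{\Omega_i}}/\abs{C_i}.
\]
Given integers $m_i,m'_i\geq0$, repeat the pair $(C_i,J_i)$ in the tower
$m_i+m'_i$ times. Let $x$ range over $J_i$ in $m_i$ of these copies, and over
$C_i$ in the others. Proposition \ref{p:count}(a), \eqref{e:group-fourier} and
\eqref{e:add-fourier} give
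\[
\sum_\psi\psi(1)^2\prod_i s_i(\psi)^{m_i}s'_i(\psi)^{m'_i}
=\sum_\Omega\abs{\Omega}\prod_i s_i(\Omega)^{m_i}s'_i(\Omega)^{m'_i}.
\]
The two sides are the moments of two finitely supported measures on the space with
coordinates $(s_i,s'_i)$, so these measures are equal. Compare the masses of the
set where $s_r=d^{-2}$ and $s'_i=s_i$ for all $i$. They are $d^2$ times the two
numbers in the statement.
\end{proof}

\subsection{Proof of Theorem \ref{t:main2}}\label{ss:proof2}

\subsubsection{Chains}

A \emph{chain} is a sequence of subalgebras $A=B_0\supsetneq\dots\supsetneq B_r$
such that $J_i:=J(B_i)$ is contained in $B_{i+1}$ for $i<r$. Put $B_{r+1}=B_r$.
With the notation of the previous subsection, we say that $\psi\in\Irr(1+J_r)$
\emph{belongs} to the chain if $(B_i)_{\chi_i}=B_{i+1}$ for $0\leq i\leq r$.
Similarly, an orbit $\Omega\subset J_r^\vee$ belongs to the chain if
$(B_i)_{\Omega_i}=B_{i+1}$ for $0\leq i\leq r$.

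The process \eqref{e:process} uses only the restriction of $f$ to the last
radical, and every character of that radical extends to $A$. Hence admissible
pairs $(B,\Omega)$ correspond bijectively to pairs $(B_\bullet,\Omega)$ in which
$\Omega$ belongs to the chain $B_\bullet$. Here $B=B_r$.

Fix a chain. For any subalgebras $C_i$ with $B_{i+1}\subset C_i\subset B_i$, the
pairs $(C_i,J_i)$ form a tower. By Proposition \ref{p:stable}, the number of
$\psi$ of degree $d$ with $(B_i)_{\chi_i}\supset C_i$ for all $i$ equals the number
of $\Omega$ of size $d^2$ with $(B_i)_{\Omega_i}\supset C_i$ for all $i$. Both
$(B_i)_{\chi_i}$ and $(B_i)_{\Omega_i}$ are subalgebras, the former by the proof of
Theorem \ref{t:main1}. M\"obius inversion in the $C_i$ now shows that as many
characters of degree $d$ as orbits of size $d^2$ belong to the chain.

The stabilizer in $A^\times$ of a pair $(B_\bullet,\psi)$ with $\psi$ belonging to
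$B_\bullet$ is $B_r^\times$. Indeed, an element of the stabilizer fixes $\chi_0$,
so lies in $B_1^\times$; it fixes $\chi_1$, so lies in $B_2^\times$; and so on. The
same holds for pairs $(B_\bullet,\Omega)$. We conclude that there is an
$A^\times$-equivariant bijection $(B_\bullet,\Omega)\mapsto(B_\bullet,\psi)$ that
preserves the chain and satisfies $\psi(1)=\abs{\Omega}^{1/2}$.

\subsubsection{Clifford theory}

Consider triples $(B_\bullet,\psi,\pi')$, where $\psi$ belongs to $B_\bullet$ and
$\pi'\in\Irr(B_r^\times)$ lies over $\psi$. We claim that inducing $\pi'$ to
$A^\times$ gives a bijection from the set of conjugacy classes of such triples
onto $\Irr(A^\times)$.

We use induction on $\abs{A}$. By the Clifford correspondence
\cite[Theorem 6.11]{IsB}, the elements of $\Irr(A^\times)$ correspond to the
conjugacy classes of pairs $(\chi_0,\pi_1)$, where $\chi_0\in\Irr(1+J_0)$ and
$\pi_1$ is an irreducible character of $A_{\chi_0}^\times$ over $\chi_0$. The pairs
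with $A_{\chi_0}=A$ are the triples with $r=0$. Otherwise put $B_1=A_{\chi_0}$, an
algebra of size at most $n$. By the induction hypothesis, $\pi_1$ corresponds to a
$B_1^\times$-conjugacy class of triples for $B_1$. As $\chi_0$ is
$B_1^\times$-invariant, $\pi_1$ lies over $\chi_0$ if and only if the character
$\psi$ in these triples does. Placing $A$ at the head of their chains therefore
gives exactly the triples for $A$ with $r>0$. This proves the claim.

\subsubsection{Extension of characters}

It remains to describe the characters $\pi'$ over a given $\psi$. Put $B=B_r$. The
character $\psi$ is $B^\times$-invariant, and the obstruction to extending it to
$B^\times$ is a class in $H^2(\overline B^\times,\bC^\times)$. Since $1+J(B)$ is a
$p$-group, this class vanishes on the Sylow $\ell$-subgroups for all $\ell\neq p$
\cite[Corollary 8.16]{IsB}. A Sylow $p$-subgroup of $\overline B^\times$ lies in a
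product of groups $SL_m(\bF_{q})$ with $q$ a power of $p$. For $p\geq5$ these
groups are perfect and have trivial Schur multiplier \cite{St}, and the same is
true of their product. So the class vanishes, and $\psi$ has an extension
$\widetilde\psi$. By Gallagher's theorem \cite[Corollary 6.17]{IsB}, the map
$\tau\mapsto\widetilde\psi\tau$ is a bijection from $\Irr(\overline B^\times)$ onto
the set of irreducible characters of $B^\times$ over $\psi$. The character induced
from $\widetilde\psi\tau$ has degree $[A^\times:B^\times]\abs{\Omega}^{1/2}\tau(1)$.
\qed

\subsection{Proof of Theorem \ref{t:groups}}

We are now in Case G of \S\ref{ss:setup}. The equation
\begin{equation}\label{e:stabilizer}
\Ad(\phi(y))-1=\ad(y)\circ v(y)
\end{equation}
has the formal solution $\phi=\exp$, $v=(e^{\ad y}-1)/\ad y$. By Lemma
\ref{l:approx}, it has an algebraic equivariant solution in which $\phi$ is tangent
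to the identity and $v$ is an operator series. Choose a multiple $N(G,\lambda)$ of
the integer in Theorem \ref{t:linear} such that, over $\Lambda=\bZ[1/N(G,\lambda)]$,
the series $\phi$ and $v$ are defined, $G$ is smooth, and the $z_j$ form a basis of
$\cI/\cI^2$. Here $\cI\subset\Lambda[G]$ is the augmentation ideal.

\subsubsection{Coordinates on $\Gamma$}

Say that a function $\varphi$ has weight $w$ if
$\varphi(\lambda(t)h\lambda(t)^{-1})=t^w\varphi(h)$. Put $\fa_w=R$ for $w>0$ and
$\fa_w=\fm$ for $w\leq0$. Then $\Gamma$ consists of the $h\in G(R)$ such that
$\varphi(h)\in\fa_w$ for all $w$ and all $\varphi\in\cI$ of weight $w$.

Suppose that finitely many variables are given integer weights, and that each
variable of weight $w'$ is given a value in $\fa_{w'}$. Then a nonconstant monomial
of weight $w$ has its value in $\fa_w$. For fixed $w$ this value is $0$ in large
degree, since the monomial then has many factors of nonpositive weight. Thus
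equivariant formal maps over $\Lambda$ can be evaluated on powers of $\fk$,
compatibly with composition. In particular, $\Theta_g$ and $\phi$ give
permutations, and $u_g$ and $v$ give automorphisms of the additive group $\fk$.

Let $\widehat\varphi$ be the expansion of $\varphi\in\Lambda[G]$ in the $z_j$. For
$x\in\fk$, the map $\varphi\mapsto\widehat\varphi(x)$ is a ring homomorphism, and
it defines a point of $\Gamma$ with coordinates $x$. Conversely, let $h\in\Gamma$
and let $\varphi$ have weight $w$. The difference between $\varphi$ and the part of
$\widehat\varphi(z)$ of degree less than $m$ lies in $\cI^m$. It is therefore a
combination of monomials of weight $w$ and degree at least $m$ in a fixed finite
set of homogeneous algebra generators taken from $\cI$. For large $m$ these vanish
at $h$, so $\varphi(h)=\widehat\varphi(z(h))$. Hence $z:\Gamma\to\fk$ is a
bijection. The same argument for $G\times G$ shows that it identifies the product
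and the commutator with $*$ and $c$.

\subsubsection{Counting}

By Theorem \ref{t:linear}, the equations $\Phi_g=0$ and $\mu_g=0$ have the same
number of solutions in $\fk^{2g}$. The average of all commutators in $\Gamma$ acts
by $\chi(1)^{-2}$ in the representation with character $\chi$. For $f\in\fk^\vee$,
the average of $f([x,y])$ over $\fk^2$ is $[\fk:\fk_f]^{-1}$, where $\fk_f$ is the
set of $y\in\fk$ such that $f([y,x])=1$ for all $x\in\fk$. By
\eqref{e:stabilizer}, $\phi$ maps $\fk_f$ bijectively onto the stabilizer of $f$ in
$\Gamma$. So $[\fk:\fk_f]$ is the size of the orbit $\Omega$ of $f$. Formulas
\eqref{e:group-fourier} and \eqref{e:add-fourier} now give
\[
\sum_{\chi\in\Irr(\Gamma)}\chi(1)^{2-2g}=\sum_\Omega\abs{\Omega}^{1-g}
\qquad\text{for all }g\geq1,
\]
and the theorem follows. \qed

\appendix
\section*{Appendix: Algebraic power series}
\setcounter{section}{1}
\setcounter{subsection}{0}
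\setcounter{thm}{0}

All power series in this appendix have coefficients in $\bQ$.

\subsection{Denominators}

\begin{lem}[Eisenstein]\label{l:eisenstein}
The coefficients of an algebraic power series lie in $\bZ[1/N]$ for some $N$.
\end{lem}

\begin{proof}
The algebraic series in variables $X$ form the henselization of $\bQ[X]$ at the
origin. So each of them is a component of a solution $Y(X)$ of a polynomial system
$F(X,Y)=0$ whose Jacobian in $Y$ is invertible at $(0,Y(0))$. Choose $N$ so that
$F$, $Y(0)$ and the inverse of this Jacobian are defined over $\bZ[1/N]$, and
solve for $Y$ degree by degree.
\end{proof}

\subsection{Approximation}

We use the nested form of Artin's approximation theorem, due to D.~Popescu
\cite{Po}; see also \cite{Ro}.

\begin{thm}\label{t:popescu}
Let $f(X,Y)$ be a finite tuple of algebraic power series in $X=(X_1,\dots,X_s)$
and $Y=(Y_1,\dots,Y_l)$. Suppose that $f(X,\widehat Y)=0$ for some formal series
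$\widehat Y_i\in\bQ[[X_1,\dots,X_{s_i}]]$ without constant term. Then for every $m$
there is a solution in algebraic series $Y_i\in\bQ[[X_1,\dots,X_{s_i}]]$ that
agrees with $\widehat Y$ in degrees less than $m$.
\end{thm}

Equivariance is imposed by passing to invariants, as in \cite{BM}.

\begin{lem}\label{l:approx}
Let a reductive group $H$ over $\bQ$ act linearly on spaces $E,E',F,F'$, and let
$\sigma:E\to E'$ be an equivariant polynomial map with $\sigma(0)=0$. Let $f$ be a
finite tuple of algebraic power series on $E\times F\times F'$. Suppose that the
system
\[
f\bigl(X,Y(X),Y'(\sigma(X))\bigr)=0
\]
has a solution in $H$-equivariant formal maps $Y:E\to F$ and $Y':E'\to F'$. Then it
has a solution in algebraic $H$-equivariant formal maps with the same linear
terms. (The unknown $Y'$ may be absent.)
\end{lem}

\begin{proof}
Choose homogeneous generators $Z=(Z_j)$ of positive degree for the algebra of
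invariant polynomials on $E$, and finitely many homogeneous generators $M_i$ for
the module of equivariant polynomial maps $E\to F$ over this algebra. Choose $Z'$
and $M'_i$ in the same way for $E'$ and $F'$. The given solution can be written as
\[
Y=\sum M_i\,P_i(Z),\qquad Y'=\sum M'_i\,P'_i(Z'),
\]
where $P_i$ and $P'_i$ are formal series, without constant term if $M_i$
(respectively $M'_i$) is constant. Introduce new variables $\zeta,\zeta'$. The
series
\[
f\Bigl(X,\ \sum M_i(X)P_i(\zeta),\ \sum M'_i(\sigma(X))P'_i(\zeta')\Bigr)
\]
vanishes when $\zeta=Z(X)$ and $\zeta'=Z'(\sigma(X))$. Hence it equals
\[
\sum_j Q_j\cdot\bigl(\zeta_j-Z_j(X)\bigr)+\sum_j Q'_j\cdot\bigl(\zeta'_j-Z'_j(\sigma(X))\bigr)
\]
for some formal series $Q_j,Q'_j$ in $(\zeta',\zeta,X)$.

Regard this equality as a system for the nonconstant parts of
$P'_i,P_i,Q_j,Q'_j$. We let $P'_i$ depend on $\zeta'$, let $P_i$ depend on
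$(\zeta',\zeta)$, and let $Q_j,Q'_j$ depend on all the variables. Theorem
\ref{t:popescu} gives an algebraic solution that agrees with the formal one in
degrees at most $1$. Then
\[
Y=\sum M_i\,P_i(Z'\circ\sigma,Z),\qquad Y'=\sum M'_i\,P'_i(Z')
\]
have the required properties, because $Z$ and $Z'\circ\sigma$ are invariant.
\end{proof}

\subsection{Averaging}

\begin{lem}\label{l:average}
Let $H$ be a product of general linear groups over $\bQ$, acting linearly on $E$
and $F$, and let $f,f':E\to F$ be $H$-equivariant formal maps. If
$f\circ\kappa=f'$ for some formal automorphism $\kappa$ tangent to the identity,
then this holds for some such $\kappa$ that commutes with $H$.
\end{lem}

\begin{proof}
Let $\mathcal Y$ be the group of formal automorphisms $\eta$ of $E$, tangent to the
identity, with $f\circ\eta=f$. It is normalized by $H(\bQ)$. It is closed under
rational powers, because $(\eta^r)^*=\sum_j\binom rj(\eta^*-1)^j$ fixes every
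series that $\eta^*$ fixes. For $m\geq2$, let $V_m$ be the space of homogeneous
polynomial maps $E\to E$ of degree $m$. Let $V'_m$ be the set of $e\in V_m$ such
that some $\eta\in\mathcal Y$ equals $\id+e$ up to terms of higher degree. By the
above, $V'_m$ is a linear subspace stable under $H(\bQ)$, and hence a
subrepresentation of $H$.

Suppose that the terms of $\kappa$ of degree less than $m$ commute with $H$, and
let $\kappa_m$ be its term of degree $m$. For $h\in H(\bQ)$ we have
$f\circ h\kappa h^{-1}=f'$, so $h\kappa h^{-1}\kappa^{-1}\in\mathcal Y$. This
automorphism equals $\id+(h\kappa_mh^{-1}-\kappa_m)$ up to terms of higher degree.
Thus $\kappa_m$ is $H$-invariant modulo $V'_m$. By complete reducibility,
$\kappa_m-e$ is invariant for some $e\in V'_m$. Choose $\eta\in\mathcal Y$
corresponding to $e$, and replace $\kappa$ by $\eta^{-1}\circ\kappa$. This preserves
the equation and the terms of lower degree, and makes the term of degree $m$
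invariant. The process converges as $m\to\infty$.
\end{proof}

\end{document}
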